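\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\allowdisplaybreaks

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\gr}[1]{\sqrt{-1}\partial #1\wedge\overline{\partial} #1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\B}{{\mathbb B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Uniform $L^\infty$ estimates: the sharp entropy range]{Uniform $L^\infty$ estimates from subsolutions: the sharp entropy range and a question of Ko\l odziej}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guo and Phong showed that a $\mathcal C$-subsolution of a fully nonlinear equation gives an $L^\infty$ estimate which is uniform over background K\"ahler metrics of bounded $p$-Nash entropy, $p>n$. For classes in a compact subset of the K\"ahler cone, we show that when $p>n-1$ the estimate is uniform if and only if the potentials of the metrics are bounded. The exponent $n-1$ is optimal, and the endpoint is decided on projective manifolds. The examples answer Ko\l odziej's bounded subsolution question in the negative, on every projective manifold of dimension at least two.
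\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two problems which turn out to be closely related. The first comes from the $\mathcal C$-subsolutions of Guan \cite{Gu} and Sz\'ekelyhidi \cite{Sz}. Guo and Phong \cite{GP} proved that such a subsolution gives an $L^\infty$ bound which stays uniform as the background K\"ahler metric degenerates, provided that its $p$-Nash entropy is bounded for some $p>n$. The second is a question of Ko\l odziej \cite[Question 15]{DGZ}: if a probability measure on a compact K\"ahler manifold is dominated by a multiple of the Monge-Amp\`ere measure of a bounded potential, does it have a bounded potential itself? The answer is yes in domains of $\C^n$ \cite{K95}, and also for H\"older continuous potentials \cite{DDGHKZ}. To our knowledge the question has remained open. The condition $p>n$ is the one which bounds the potential of the background metric, so one may ask how much entropy is still needed once that potential is known to be bounded. Our goal is to find the exact amount.

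\medskip
We first describe the equations. Let $(X,\omega_X)$ be a compact connected K\"ahler manifold of dimension $n\ge2$, with $\int_X\omega_X^n=1$. Let $\omega$ be another K\"ahler metric and $\chi$ a smooth closed real $(1,1)$-form. Write $\chi_\varphi=\chi+\ddbar\varphi$, and let $\lambda[\chi_\varphi]$ be the eigenvalues of $\chi_\varphi$ with respect to $\omega$. We consider
\begin{equation}\label{main}
f(\lambda[\chi_\varphi])=e^F,\qquad \lambda[\chi_\varphi]\in\Gamma .
\end{equation}
Here $\Gamma$ is an open symmetric convex cone which contains the positive orthant $\Gamma_n$ and lies in $\{\sum\lambda_i>0\}$, and $f$ is symmetric with $\partial f/\partial\lambda_i>0$.

\begin{definition}
A smooth form $\chi'=\chi-\ddbar\theta$ is a $(\delta,R)$-subsolution if, at each $x\in X$, every $\lambda\in\Gamma\cap(\lambda[\chi']-\delta{\mathbf 1}+\Gamma_n)$ with $f(\lambda)=e^{F(x)}$ satisfies $|\lambda|\le R$. Here $\delta,R>0$ and ${\mathbf 1}=(1,\dots,1)$.
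\end{definition}

As in \cite{GP}, we always assume that, for some $\kappa_1,\kappa_2\ge0$,
\begin{equation}\label{trace}
-n\kappa_1\le\tr_\omega\chi'\le\kappa_2 .
\end{equation}
We call a set of K\"ahler metrics {\em uniform} if, for $\omega$ in this set and all $C^2$ solutions of all equations \eqref{main}, $\osc(\varphi+\theta)$ is bounded in terms of $\delta,R,\kappa_1,\kappa_2$ alone. Put
$$\mu_\omega=\frac{\omega^n}{\int_X\omega^n}=e^{F_\omega}\omega_X^n,\qquad {\mathcal N}_p(\omega)=\int_X|F_\omega|^p\,d\mu_\omega .$$
The main theorem of \cite{GP} says that the conditions $[\omega]\cdot[\omega_X]^{n-1}\le A$, ${\mathcal N}_p(\omega)\le K$ with $p>n$, and $e^{F_\omega}\ge\gamma$ define a uniform set, where $\gamma\geq 0$ is a continuous function with a small zero set. The lower bound $\gamma$ enters through the Green's function, and it was removed from the Green's function estimates in \cite{GT,GPSS2}. Liu \cite[\S8]{L} replaced $|F_\omega|^p$ by $H(F_\omega)$, for any increasing $H$ with $\int^\infty H^{-1/n}<\infty$; see also \cite{Q}. This is Ko\l odziej's condition \cite{K98}, and it again bounds the potential of $\omega$.

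\medskip
In Section 2 we characterize all uniform sets by means of the Monge-Amp\`ere equation. Section 3 contains the main estimate: if $\omega=\omega_0+\ddbar\rho$ with $\omega_0$ comparable to $\omega_X$, and ${\mathcal N}_p(\omega)\le K$ for some $p>n-1$, then
$$\osc(\varphi+\theta)\le C(1+\osc\rho),$$
and the dependence on $\rho$ is optimal. In Section 4 we show that the entropy condition cannot be weakened. On a projective manifold, bounds on $\osc\rho$ and ${\mathcal N}_p(\omega)$ give a uniform set exactly when $p>n-1$ or $(n,p)=(2,1)$. The same construction answers Ko\l odziej's question in the negative.

Two restrictions should be noted. The examples and the case $(n,p)=(2,1)$ use projectivity. For classes tending to the boundary of the K\"ahler cone, Section 2 applies, but we obtain no new range of exponents.

\section{Arbitrary K\"ahler metrics}

For $\Lambda\ge1$ we set
$$M_\Lambda(\omega)=\sup\{\osc\psi:\ \psi\in C^\infty(X),\ \omega_\psi>0,\ \omega_\psi^n\le\Lambda\omega^n\}.$$
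It is finite by Yau's estimate \cite{Y}. We write $\Delta=\tr_\omega\ddbar$.

\begin{theorem}\label{thm1}
Let $\omega$ be any K\"ahler metric, $\varphi$ a $C^2$ solution of \eqref{main}, and $\chi'$ a $(\delta,R)$-subsolution satisfying \eqref{trace}. Then
$$\osc(\varphi+\theta)\le(\delta+4\Lambda\kappa_2)M_\Lambda(\omega),\qquad \Lambda=2\Big(\frac{2(R+\delta+\kappa_1)}{\delta}\Big)^n .$$
A set of metrics is uniform if and only if each $M_\Lambda$ is bounded on it.
\end{theorem}

The proof compares $\varphi$ with solutions of auxiliary Monge-Amp\`ere equations, as in \cite{GPT,GPS,GP}. It needs neither an iteration nor the Green's function.

\begin{lemma}\label{aux}
If $E\subset X$ is compact, $\Lambda\ge1$ and $\Lambda\mu_\omega(E)<1$, there is a K\"ahler metric $\omega_\psi$ with $\omega_\psi^n\le\Lambda\omega^n$ on $X$ and equality on $E$.
\end{lemma}
\noindent{\em Proof of Lemma \ref{aux}.} Take a smooth $0\le\xi\le1$ with $\xi=1$ on $E$ and $\Lambda\int\xi\,d\mu_\omega<1$. For a suitable $c\in(0,1]$, Yau's theorem solves $\omega_\psi^n=(\Lambda\xi+c(1-\xi))\omega^n$. \hfill Q.E.D.

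\medskip
\noindent{\em Proof of Theorem \ref{thm1}.} Let $u=\varphi+\theta$, so that $\chi_\varphi=\chi'_u$, and let $\epsilon=1/(2\Lambda)$. Choose $s$ with $\mu_\omega(u<s)\le\epsilon\le\mu_\omega(u\le s)$, and let $\sigma>0$. Apply Lemma \ref{aux} to $E_1=\{u\le s-\sigma\}$ with the constant $\Lambda$, and to $E_2=\{u\ge s+\sigma\}$ with the constant $1+\epsilon$. This gives $\psi_1,\psi_2$, both of oscillation at most $M_\Lambda(\omega)$.

At a minimum point of $u-\frac\delta2\psi_1$ we have $\delta\omega+\ddbar u\ge\frac\delta2\omega_{\psi_1}>0$. By the min-max principle, the ordered eigenvalues of $\chi'_u$ exceed those of $\chi'-\delta\omega$, and hence $|\lambda[\chi'_u]|\le R$. Taking traces,
$$\tfrac\delta2\, n(\omega_{\psi_1}^n/\omega^n)^{1/n}\le n\delta+\Delta u\le n(R+\delta+\kappa_1).$$
So this point is not in $E_1$, and $\min u\ge s-\sigma-\frac\delta2M_\Lambda(\omega)$.

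Next, $\Delta u>-\kappa_2$ on $X$, while on $E_2$ we have $\Delta\psi_2\ge n((1+\epsilon)^{1/n}-1)\ge\epsilon/2$. Thus $u+4\Lambda\kappa_2\psi_2$ has no maximum point in $E_2$, and $\max u\le s+\sigma+4\Lambda\kappa_2M_\Lambda(\omega)$. Letting $\sigma\to0$ gives the estimate.

Conversely, for any $\Lambda\ge1$, each $\psi$ in the definition of $M_\Lambda(\omega)$ solves \eqref{main} with $f=(\prod\lambda_i)^{1/n}$, $\chi=\omega$ and $e^{nF}\le\Lambda$. The form $\omega$ is then a $(\frac12,n2^n\Lambda)$-subsolution, with $\kappa_1=0$ and $\kappa_2=n$. \hfill Q.E.D.

\medskip
\noindent{\bf Remark 2.1.} Suppose that $[\omega]\cdot[\omega_X]^{n-1}\le A$ and ${\mathcal N}_p(\omega)\le K$ with $p>n$. If $\omega_\psi^n\le\Lambda\omega^n$, then ${\mathcal N}_p(\omega_\psi)$ is bounded too. By the estimate of \cite{GPTW}, in the form used in \cite{GPSS}, the normalized potentials of $\omega$ and $\omega_\psi$ lie within a bounded distance of the same envelope. Hence $M_\Lambda(\omega)$ is bounded, and Theorem \ref{thm1} contains the main theorem of \cite{GP}, without the function $\gamma$.

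\section{The case of bounded potentials}

In this section
\begin{equation}\label{class}
\omega=\omega_0+\ddbar\rho,\qquad A^{-1}\omega_X\le\omega_0\le A\omega_X,
\end{equation}
where $\omega_0$ is smooth and closed. Every compact subset of the K\"ahler cone has such representatives for some $A$. By a {\em weight} we mean a nonincreasing function $w$ on $[1,\infty)$ with $w(t)\ge ct^{-2n}$ for some $c>0$. The last condition is harmless, since adding $t^{-2n}$ to $w$ does not affect the convergence of $\int^\infty w^{1/(n-1)}$. We measure the size of the volume form by
\begin{equation}\label{tail}
\mu_\omega(F_\omega>t)\le w(t)\qquad\text{for all }t\ge1 .
\end{equation}
Our main theorem is the following.

\begin{theorem}\label{thm2}
Let $\omega$ be a K\"ahler metric as in \eqref{class}. Assume either that

{\rm(a)} \eqref{tail} holds for a weight with $\int_1^\infty w(t)^{1/(n-1)}dt<\infty$, or that

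{\rm(b)} $X$ is a projective surface and ${\mathcal N}_1(\omega)\le K$.

\noindent Then for every $\Lambda\ge2$,
\begin{equation}\label{two}
\frac1{2n}\osc\rho-C\le M_\Lambda(\omega)\le C(1+\osc\rho),
\end{equation}
where $C$ depends only on $X,\omega_X,A,\Lambda$ and on $w$ or $K$. Consequently, for $\varphi$ and $\chi'$ as in Theorem \ref{thm1},
$$\osc(\varphi+\theta)\le C'(1+\osc\rho),$$
where $C'$ depends on $\delta,R,\kappa_1,\kappa_2$ in place of $\Lambda$. A set of such metrics is uniform if and only if $\osc\rho$ is bounded on it.
\end{theorem}

By Chebyshev's inequality, (a) follows from a bound on ${\mathcal N}_p(\omega)$ with $p>n-1$. It also follows from a bound on $\int H(F_\omega)d\mu_\omega$ with $H$ positive and increasing and $\int^\infty H^{-1/(n-1)}<\infty$.

We fix some notation. Let $\psi$ be as in the definition of $M_\Lambda(\omega)$, and put
$$\phi=\rho+\psi,\qquad \alpha=\omega_0+\ddbar\phi=\omega_\psi,$$
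normalized by $\sup\rho=\sup\phi=0$. We write $|E|$ for the volume of $E$ with respect to $\omega_X$, or for Lebesgue measure if $E\subset\C^m$. For $t\ge0$,
\begin{equation}\label{small}
\int_E\alpha^n\le C\mu_\omega(E)\le C\big(e^t|E|+\mu_\omega(F_\omega>t)\big).
\end{equation}
Both $\phi$ and $\rho$ are $A\omega_X$-plurisubharmonic, so they are bounded in $L^1$. Hence, uniformly,
\begin{equation}\label{decay}
\int_{\{\phi\le-L\}}\alpha^n+\mu_\omega(\rho\le-L)\longrightarrow0\qquad\text{as }L\to\infty .
\end{equation}

The hypothesis (a) is too weak to bound $\phi$. We shall show that it does bound $\phi$ on most coordinate hyperplanes, and the first lemma says that this is enough.

\begin{lemma}\label{barrier}
Fix finitely many charts $z^i$ and compact sets $Q_i\subset\{\max_j|z^i_j|\le\frac12\}$ in their domains, whose interiors cover $X$. There are $\eta_0>0$ and $C$, independent of $L$, such that if all the sets $z^i_j(\{\phi\le-L\}\cap Q_i)\subset\C$ have area at most $\eta_0$, then
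$$\phi\ge\Lambda^{1/n}\rho-L-C .$$
\end{lemma}
\noindent{\em Proof of Lemma \ref{barrier}.} Let $U=\{\phi\le-L\}$. Choose smooth functions $0\le g_{ij}\le1$ on the unit disc $\D$, equal to $1$ on $z_j^i(U\cap Q_i)$, with compact supports of area at most $2\eta_0$. Their logarithmic potentials $b_{ij}$, normalized by $\partial_\zeta\partial_{\bar\zeta}b_{ij}=g_{ij}$, satisfy $\|b_{ij}\|_{C^1(\D)}\le C\sqrt{\eta_0}$. Let $\xi_i$ be a partition of unity supported in the $Q_i$. On $U$,
$$\ddbar\sum_{i,j}\xi_i\,b_{ij}(z^i_j)\ge\sum_i\xi_i\ddbar|z^i|^2-C\sqrt{\eta_0}\,\omega_X .$$
So for small $\eta_0$, a fixed multiple $b$ of this function satisfies $|b|\le C$ on $X$ and $\ddbar b\ge\omega_0$ on $U$.

If a minimum point of $\phi-\Lambda^{1/n}(\rho+b)$ were in $U$, we would have $\alpha\ge\omega_0+\Lambda^{1/n}\omega$ there, contradicting $\alpha^n\le\Lambda\omega^n$. So the minimum is at least $-L-C$. \hfill Q.E.D.

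\medskip
Let $\D_r=\{|\zeta|<r\}$. For a compact set $P\subset\D$, let $\capa(P)$ be the infimum of $\int|\nabla h|^2$ over the continuous $h\in W^{1,2}_0(\D_2)$ with $h\ge1$ on $P$. It is monotone and subadditive, and $|P|\le C\capa(P)$ by the Poincar\'e inequality. Moreover, for an annulus $\{r<|\zeta-a|<2r\}\subset\D$,
\begin{equation}\label{circle}
\capa(P)\ge c(r)>0\quad\text{if $P$ meets every circle $|\zeta-a|=s$, $r<s<2r$.}
\end{equation}
Indeed, $1\le\max h^2\le C_r\int(h^2+|\nabla h|^2)$ on almost every such circle, and one integrates in $s$.

The next lemma is the key step. It is a version of Ko\l odziej's iteration \cite{K98} on the slices $z_1=\zeta$, in which the constant levels are replaced by subharmonic functions of $\zeta$.

\begin{lemma}\label{slice}
Let $\Omega\Subset\D^n$ be open. Let $v$ be a smooth function and $\alpha\ge0$ a smooth closed $(1,1)$-form near $\overline\Omega$, with $\ddbar v\le\alpha$, $v<0$ in $\Omega$, and $v=0$ on $\partial\Omega$. Put $m_0=\int_\Omega\alpha^n$,
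$$m_k=\sup\Big\{\int_E\alpha^n:\ E\subset\Omega,\ |E|\le\pi e^{-2^k}\Big\}\quad(k\ge1),\qquad \tau=\sum_{k\ge0}2^km_k^{\frac1{n-1}} .$$
Then for every $\epsilon>0$, the set $P=z_1(\{z\in\Omega:v\le-\epsilon\})$ satisfies
$$\capa(P)\le C_n\,\epsilon^{-2}\,\tau^{2(n-1)/n}.$$
\end{lemma}
\noindent{\em Proof of Lemma \ref{slice}.} Extend $v|_\Omega$ by zero to a continuous function $\bar v(\zeta,z')$ on $\C\times\C^{n-1}$. Let $q_0=0$, and for $k\ge1$ let
$$q_k(\zeta)=\max\big\{s\le0:\ |\{z':\bar v(\zeta,z')<s\}|\le e^{-2^k}\big\}.$$
Since $|q_k(\zeta)-q_k(\zeta')|\le\sup_{z'}|\bar v(\zeta,z')-\bar v(\zeta',z')|$, the $q_k$ are continuous. They are supported in $\D$ and decrease to $\min_{z'}\bar v(\zeta,z')$.

Let $\psi_k$ be the largest subharmonic function on $\D_2$ lying below $q_k$. It is continuous and vanishes on $\partial\D_2$, and $\nu_k=\ddbar\psi_k$ is carried by $\{\psi_k=q_k\}\cap\overline\D$. The energy $e_k=\int(-\psi_k)d\nu_k$ is a fixed multiple of $\int|\nabla\psi_k|^2$. Testing against a cutoff function gives $\nu_k(\D_2)\le Ce_k^{1/2}$. Integration by parts gives
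\begin{equation}\label{energy}
0\le e_{k+1}-e_k=\int(\psi_k-\psi_{k+1})\,d(\nu_k+\nu_{k+1})\le2\int(\psi_k-\psi_{k+1})\,d\nu_{k+1}.
\end{equation}

Fix $k\ge0$, and put $\tilde\psi=\frac12(\psi_k+\psi_{k+1})$ and $E=\{\bar v<\tilde\psi(z_1)\}\subset\Omega$. Since $\tilde\psi\le q_k$, we have $\int_E\alpha^n\le m_k$. Let $E_\zeta$ be the slice of $E$ and $m(\zeta)=\int_{E_\zeta}\alpha^{n-1}$. We have $v\ge\tilde\psi(z_1)$ on $\partial\Omega$, and both functions become plurisubharmonic after adding the same multiple of $|z|^2$. So the comparison principle with respect to the closed positive form $\alpha^{n-1}$ gives
\begin{equation}\label{comp}
\frac12\int m\,d\nu_{k+1}\le\int_E\ddbar\tilde\psi\wedge\alpha^{n-1}\le\int_E\ddbar v\wedge\alpha^{n-1}\le m_k .
\end{equation}

We {\bf claim} that if $\psi_{k+1}(\zeta)=q_{k+1}(\zeta)$, then
\begin{equation}\label{claim}
d:=\tilde\psi(\zeta)-\psi_{k+1}(\zeta)\le C2^km(\zeta)^{\frac1{n-1}} .
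\end{equation}
We may assume $d>0$. Let $0<\sigma<d/2$ and $u=\bar v(\zeta,\cdot)-\tilde\psi(\zeta)$. Fix a ball $B\subset\C^{n-1}$ containing $\overline\D^{\,n-1}$. Choose a smooth positive volume form on $\overline B$, of mass at most $m(\zeta)+\sigma$, which is strictly larger than $\alpha^{n-1}$ on the compact set $\{u\le-\sigma\}\subset E_\zeta$. By \cite{CKNS} it equals $(\ddbar\tilde u)^{n-1}$ for a smooth plurisubharmonic $\tilde u$ which vanishes on $\partial B$.

The function $u-\tilde u$ has no local minimum in $\{u<-\sigma\}$, since we would have $\alpha\ge\ddbar u\ge\ddbar\tilde u$ at such a point. Hence $u\ge\tilde u-\sigma$ on $\{u\le-\sigma\}$. In particular $-\tilde u\ge d-2\sigma$ on $\{u<-d+\sigma\}$, and this set has measure greater than $e^{-2^{k+1}}$ by the definition of $q_{k+1}$. On the other hand, Ko\l odziej's inequality \cite[\S2.5]{K98} provides $c,C>0$, depending only on $B$, such that
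\begin{equation}\label{exp}
\int_B\exp\Big(-c\,\tilde u\Big/\Big(\int_B(\ddbar\tilde u)^{n-1}\Big)^{\frac1{n-1}}\Big)\le C .
\end{equation}
Thus $d-2\sigma\le C2^k(m(\zeta)+\sigma)^{1/(n-1)}$. Letting $\sigma\to0$ proves the claim.

By \eqref{comp} and \eqref{claim}, $\int(\psi_k-\psi_{k+1})^{n-1}d\nu_{k+1}\le C2^{k(n-1)}m_k$. By \eqref{energy} and H\"older's inequality,
$$e_{k+1}-e_k\le C2^km_k^{\frac1{n-1}}\,e_{k+1}^{\frac{n-2}{2(n-1)}} .$$
Since $e_0=0$ and $e_k$ is nondecreasing, summing gives $e_l\le C\tau^{2(n-1)/n}$ for all $l$. By compactness, $\psi_l\le q_l\le-\epsilon/2$ on $P$ for large $l$. We conclude by using $-2\psi_l/\epsilon$ as a test function. \hfill Q.E.D.

\medskip
To apply Lemma \ref{slice} on $X$ we need a lower bound for $\phi$ on the boundary of a small polydisc. It will come from a descending induction on the level. Fix finitely many charts $z^i$ whose images contain $\overline\D^{\,n}$, such that the sets $Q_i'=\{\max_j|z^i_j|<\frac14\}$ cover $X$. Let $Q_i=\{\max_j|z^i_j|\le\frac12\}$ and
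$${\mathcal S}(L)=\sum_{i,j}\capa\big(z^i_j(\{\phi\le-L\}\cap Q_i)\big).$$

\begin{lemma}\label{global}
Assume {\rm(a)}. For every $\eta>0$ there is $L_0$, depending only on $\eta,X,\omega_X,A,\Lambda,w$, such that ${\mathcal S}(L_0)\le\eta$.
\end{lemma}
\noindent{\em Proof of Lemma \ref{global}.} Choose $r\in(0,\frac18)$ so small that, for $x\in Q_i'$, the closed polydisc of radius $2r$ about $x$ in the chart $z^i$ lies in $\{\max_j|z^{i'}_j|<1\}$ whenever it meets $Q_{i'}$. Choose $c>0$ with $c\,\ddbar|z^i|^2\le A^{-1}\omega_X$ on the unit polydisc of each chart, and set $\epsilon=cr^2/3$. We may assume that $\eta$ is less than the constant $c(r)$ in \eqref{circle}. It suffices to find $L_0$ such that
\begin{equation}\label{step}
L\ge L_0,\quad{\mathcal S}(L+\epsilon)\le\eta\qquad\Longrightarrow\qquad{\mathcal S}(L)\le\eta,
\end{equation}
because ${\mathcal S}(L_0+l\epsilon)=0$ for large integers $l$.

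Suppose ${\mathcal S}(L+\epsilon)\le\eta$. Let $x\in Q_i'$ and $z=z^i$. By \eqref{circle} there are radii $r_j\in(r,2r)$ such that $\phi>-L-\epsilon$ on the boundary of $D=\{|z_j-z_j(x)|<r_j\text{ for all }j\}$. The function
$$v=\phi+c|z-z(x)|^2+L-2\epsilon$$
is positive on $\partial D$ and satisfies $\ddbar v\le\alpha$. So Lemma \ref{slice} applies to $\Omega=D\cap\{v<0\}$, for each coordinate of each chart $z^{i'}$ such that $Q_{i'}$ meets $D$.

By \eqref{small} with $t=2^{k-1}$, we have $m_k\le C(e^{-2^{k-1}}+w(2^{k-1}))$ for $k\ge1$. By (a), this gives a fixed summable majorant for the series $\tau$. Also $\Omega\subset\{\phi\le-L+2\epsilon\}$, so $m_k\le m_0\to0$ as $L\to\infty$, by \eqref{decay}. Hence $\tau\to0$ uniformly as $L\to\infty$.

On the ball $\{c|z-z(x)|^2<\epsilon\}$, the inequality $\phi\le-L$ implies $v\le-\epsilon$. A fixed number of these balls cover $X$, so \eqref{step} follows from Lemma \ref{slice} and subadditivity. \hfill Q.E.D.

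\medskip
\noindent{\em Proof of Theorem \ref{thm2}.} By Theorem \ref{thm1} it suffices to prove \eqref{two}. For the lower bound, use \eqref{decay} to fix $L$ such that $E=\{\rho\le-L\}$ has $\mu_\omega(E)\le\frac14$. Let $\psi'$ be given by Lemma \ref{aux} with the constant $2$. On $E$ we have $\Delta\psi'\ge n(2^{1/n}-1)>\frac12$, while $\Delta\rho<n$. So $\rho-2n\psi'$ has no minimum point in $E$, and $\osc\rho\le L+2nM_2(\omega)$.

In case (a), Lemmas \ref{global} and \ref{barrier} give
\begin{equation}\label{rel}
\Lambda^{1/n}\rho-C\le\phi\le0 .
\end{equation}
Since $\psi=\phi-\rho$, it follows that $M_\Lambda(\omega)\le\Lambda^{1/n}\osc\rho+C$.

In case (b) the series $\tau$ need not be uniformly small, and we use large affine charts instead. Every point of $X$ has local coordinates of the form $z=(s_1/s_0,s_2/s_0)$ centered at it, where $\Pi=[s_0:s_1:s_2]:X\to{\mathbb P}^2$ is finite. We use finitely many such charts in Lemma \ref{barrier}. Each $z$ is a finite map from the affine surface $Y=\{s_0\ne0\}$ to $\C^2$.

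Lemma \ref{slice} remains true for $\Omega\Subset z^{-1}(\D^2)\subset Y$, with $|z(E)|$ in place of $|E|$. Only three changes are needed in its proof. First, $\bar v$ is the minimum over the fibers of $z$ of the extension by zero; it is continuous because $z$ is open and proper. Second, \eqref{comp} is obtained with a strictly plurisubharmonic function on $Y$ in place of $|z|^2$. The finitely many singular curves $z_1=\zeta$ can be ignored, as $\nu_{k+1}$ has no atoms. Third, $\tilde u$ is the Green potential on $B$ of the push-forward of ${\mathbf 1}_{E_\zeta}\alpha$ by $z_2$. Then $\ddbar(\tilde u\circ z_2)\ge\alpha$ on $E_\zeta$, so $\tilde u\circ z_2\le v-\tilde\psi(\zeta)$ there, and \eqref{exp} holds by Jensen's inequality.

Let $S=\osc\phi$, which we may assume is at least $1$. Fix $c\in(0,1]$ with $c\,\ddbar\log(1+|z|^2)\le A^{-1}\omega_X$ on $Y$, and for $L>0$ put
$$v=\phi+c\log(1+|z|^2)+L,\qquad\Omega=\{v<0\},\qquad r=e^{S/c}.$$
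Then $\ddbar v\le\alpha$ and $|z|<r$ on $\overline\Omega$, so the lemma applies to the map $z/r$. A small negative power of the Jacobian of $\Pi$ is integrable, so H\"older's inequality gives $|E|\le C|z(E)|^{4a}$ for a fixed $a>0$. If $2^k\ge8\log r$, the sets in the definition of $m_k$ therefore have $|E|\le Ce^{-2a2^k}$. For these $k$, \eqref{small} gives
$$m_k\le Ce^{-a2^k}+C\mu_\omega(F_\omega>a2^k).$$
For the other $k$ we use $m_k\le m_0$. Since $\sum2^k\mu_\omega(F_\omega>a2^k)\le CK$, we obtain $\tau\le C+CSm_0$.

Take $\epsilon=S/2$, and recall that $\int_\D h^2\le C\log(2r)\int|\nabla h|^2$ for $h\in W_0^{1,2}(\D_{2r})$. By the scale invariance of the Dirichlet integral, the area of $\D\cap z_j(\{v\le-S/2\})$ is at most
$$CS\cdot\tau/S^2\le C/S+Cm_0 .$$
By \eqref{decay} we can fix $L$ so that $Cm_0\le\eta_0/2$. Then either $S$ is bounded by a constant, or Lemma \ref{barrier} applies at the level $L+1+S/2$ and gives $S\le\Lambda^{1/2}\osc\rho+S/2+C$. In both cases $\osc\psi\le S+\osc\rho\le C(1+\osc\rho)$. \hfill Q.E.D.

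\medskip
\noindent{\bf Remark 3.1.} The relative estimates of \cite[Theorem 3.3]{DDL} and \cite[\S2]{L} treat inequalities of the form $\alpha^n\le\Lambda\omega^n+g\,\omega_X^n$ with $\Lambda<1$. The point of \eqref{rel} is that $\Lambda>1$ is allowed.

\medskip
\noindent{\bf Remark 3.2.} A simple family covered by Theorem \ref{thm2} is $\omega_j=\omega_X+j^{-1}\ddbar(\xi\log(|z|^2+e^{-j}))$ for large $j$, where $\xi$ is a cutoff function in a chart. The potentials and ${\mathcal N}_n(\omega_j)$ are bounded, but $\mu_{\omega_j}(F_{\omega_j}\ge j)\ge cj^{-n}$. So $\int H(F_{\omega_j})d\mu_{\omega_j}\to\infty$ for every positive increasing $H$ with $\int^\infty H^{-1/n}<\infty$, and the results of \cite{GP,L} do not apply.

\section{Counterexamples}

In this section $X$ is projective, $n\ge2$, and $\omega_X$ is any K\"ahler metric of volume one. The first theorem shows that the integral condition in Theorem \ref{thm2} is necessary, even for Yau's equation with a right-hand side close to $1$.

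\begin{theorem}\label{thm3}
Let $w$ be a weight with $\int_1^\infty w^{1/(n-1)}dt=\infty$, and let $\Lambda>1$. There are K\"ahler metrics $\omega_N=\omega_X+\ddbar\phi_N$ satisfying \eqref{tail}, with $\osc\phi_N$ bounded, and K\"ahler metrics $\omega_N+\ddbar\psi_N$ such that
$$\Lambda^{-1}\omega_N^n\le(\omega_N+\ddbar\psi_N)^n\le\Lambda\omega_N^n,\qquad\osc\psi_N\to\infty .$$
\end{theorem}

The second theorem answers Ko\l odziej's question.

\begin{theorem}\label{thm4}
There are a probability measure $\mu=G\omega_X^n$, a bounded $\omega_X$-plurisubharmonic function $\rho$, and a constant $C$, such that $\mu\le C(\omega_X+\ddbar\rho)^n$, but the equation $(\omega_X+\ddbar\phi)^n=\mu$ has no bounded $\omega_X$-plurisubharmonic solution.
\end{theorem}

The measures will be concentrated in thin tubes around large hyperbolic discs. On such a disc the metric has a potential of large oscillation but bounded gradient, as in Gromov's K\"ahler hyperbolicity \cite{Gr}. The large oscillation forces the solution down, while the gradient bound lets us truncate it to a bounded subsolution. Let $\B$ be the unit ball of $\C^{n-1}$, and let $T=\D\times\B$, with coordinates $(\zeta,z')$.

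\begin{lemma}\label{tube}
There are a constant $C_1$ and open sets $W_1,W_2,\ldots\subset X$, with each point of $X$ in at most two of them, such that the following holds. For every $N$ there are a local biholomorphism $\Psi$ from a neighborhood of $\overline T$ into $W_N$, at most two-to-one on $\overline T$, and a smooth function $\Phi\ge0$ on $\overline T$, such that $\hat\omega=\Psi^*\omega_X$ satisfies
\begin{equation}\label{Phi}
\hat\omega\le\ddbar\Phi\le C_1\hat\omega,\qquad\gr{\Phi}\le C_1\hat\omega,
\end{equation}
and $\Phi(0,0)<1$, while $\Phi>N+3$ on $\partial\D\times\overline\B$.
\end{lemma}
\noindent{\em Proof of Lemma \ref{tube}.} Take general sections $s_0,\dots,s_n$ of a sufficiently ample line bundle. They have no common zero. For small $a\in\C$, the curve
$$Y_a=\{s_0+as_1+a^2s_2=0,\ \ s_j=0\text{ for }3\le j\le n\}$$
is smooth and connected of genus at least $2$. Let $W$ be a tubular neighborhood of $Y_0$ with nearest point projection $\mathrm{pr}$. Its universal cover $\widetilde W$ contains the universal cover $\widetilde Y_0\cong\D$ of $Y_0$.

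On $\widetilde Y_0$ let $\Phi_0=-\log(1-|\zeta|^2)$. Then $\ddbar\Phi_0$ is the Poincar\'e metric, which is comparable to $\omega_X$ because $Y_0$ is compact. We have $\Phi_0=\log\frac{1+\cosh\varrho}2$, where $\varrho$ is the hyperbolic distance to the origin. Since the Hessian of $\cosh\varrho$ is $\cosh\varrho$ times the hyperbolic metric, the covariant derivatives of $\Phi_0$ of orders $1,2,3$ are bounded. On $\widetilde W$ put
$$\Phi=K_1\big(\Phi_0\circ\mathrm{pr}+K_2\operatorname{dist}(\cdot,Y_0)^2\big).$$
Along $Y_0$, the form $\ddbar\operatorname{dist}^2$ is semipositive with kernel $TY_0$. So for large $K_2$, $\ddbar\Phi$ is uniformly positive at the points of $\widetilde Y_0$. By the bounds on the derivatives, \eqref{Phi} holds on $\widetilde W$, for the lift of $\omega_X$, after shrinking $W$ and choosing $K_1$ large.

For small $a$, $\mathrm{pr}:Y_a\to Y_0$ is a diffeomorphism. Hence the preimage $\widetilde Y_a\subset\widetilde W$ is a disc, on which $\Phi$ is an exhaustion with minimum less than $1$. Choose disjoint open discs $D_N$ of such parameters, and points $a_N\in D_N$. Let $W_N$ be the set of points of $X$ at which the polynomial $s_0+as_1+a^2s_2$ is nonzero and has a root in $D_N$. These sets are open, $Y_{a_N}\subset W_N$, and each point lies in at most two of them.

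Identify $\widetilde Y_{a_N}$ with $\D_r$, $r>1$, so that $\Phi(0)<1$ and $\Phi>N+3$ on $\partial\D$. A Stein submanifold has a neighborhood biholomorphic to a neighborhood of the zero section in its normal bundle \cite{Siu}, and here that bundle is trivial. So a neighborhood of $\overline\D\times\{0\}$ in $\C^n$ is identified with an open subset of $\widetilde W$. After shrinking it, the covering map gives a local biholomorphism $\Psi_0$ from it into $W_N$.

For a small polynomial map $P:\C\to\C^{n-1}$ of degree at most $2$, let $\gamma_P(\zeta)=\Psi_0(\zeta,P(\zeta))$. By Lagrange interpolation, the map
$$(\zeta_1,\zeta_2,\zeta_3,P)\longmapsto(\gamma_P(\zeta_1),\gamma_P(\zeta_2),\gamma_P(\zeta_3))\in X^3$$
is a local biholomorphism where the $\zeta_i$ are distinct. The preimage of the small diagonal has dimension $n$, while the space of $P$ has dimension $3(n-1)>n$. So for almost every $P$, the map $\gamma_P$ has no triple point on $\overline\D$.

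Fix such a $P$ close to $0$, and set $\Psi(\zeta,z')=\Psi_0(\zeta,P(\zeta)+\sigma z')$. For small $\sigma>0$ this map is at most two-to-one on $\overline T$. Otherwise, letting $\sigma\to0$ would either produce a triple point of $\gamma_P$ or contradict the local injectivity of $\Psi_0$. Pulling back $\Phi$ completes the proof. \hfill Q.E.D.

\begin{lemma}\label{block}
Let $w$ be a weight with $\int_1^\infty w^{1/(n-1)}dt=\infty$. There is $C_2\ge1$ such that, for every $N$ and every $\eta>0$, there are smooth functions $-2\le\rho_N\le0$ and $g_N\ge0$, compactly supported in $W_N$, with the following properties.

{\rm(i)} $C_2\omega_X+\ddbar\rho_N\ge0$ and $g_N\omega_X^n\le C_2(C_2\omega_X+\ddbar\rho_N)^n$.

{\rm(ii)} $\int_Xg_N\omega_X^n\le\eta$, and $\int_{\{g_N>e^{t-1}\}}g_N\omega_X^n\le\eta\,w(t)$ for $t\ge1$.

{\rm(iii)} If $\phi\le0$ is bounded and $\omega_X$-plurisubharmonic, and $(\omega_X+\ddbar\phi)^n\ge g_N\omega_X^n$, then $\inf\phi\le4-N$.
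\end{lemma}
\noindent{\em Proof of Lemma \ref{block}.} Let $\Psi,\Phi,\hat\omega$ be given by Lemma \ref{tube}. We shall choose a small $\varepsilon\in(0,1)$ and then a large $J$. Constants $C$ are independent of $N,\varepsilon,J$, and constants $C_N$ are independent of $\varepsilon,J$.

\smallskip
{\em Step 1: a radial function.} By translating and mollifying $w(ny)^{1/(n-1)}$, we find a smooth positive nonincreasing function $a_0$ on $[0,\infty)$, with bounded derivative, such that $\int^\infty a_0=\infty$ and $a_0(y)\le w(ny)^{1/(n-1)}$ for $y\ge1$. Fix a smooth nonincreasing $\xi$ with $\xi=1$ on $(-\infty,1]$ and $\xi=0$ on $[2,\infty)$. With $y=-\log|z'|^2$, put
$$a(y)=\varepsilon a_0(y)\xi(y/J),\qquad k(y)=\frac{a(y)}{1+ya(y)},\qquad h(z')=\int_y^\infty k .$$
The function $h\ge0$ is smooth on $\overline\B$ and vanishes near $0$. We have $-k'=(a^2-a')/(1+ya)^2\ge k^2$ and $\ddbar h=k\,\ddbar\log|z'|^2-k'\gr{y}$. Therefore
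\begin{equation}\label{h}
\gr{h}\le\ddbar h\le Ce^y\ddbar|z'|^2 .
\end{equation}
By Stokes' theorem, for $y_0\ge1$,
\begin{equation}\label{mass}
\begin{split}
\int_{\{y\ge y_0\}}\big(\ddbar(|z'|^2+h)\big)^{n-1}&=c_n\big(e^{-y_0}+k(y_0)\big)^{n-1}\\
&\le c_n\big(e^{-y_0}+\varepsilon w(ny_0)^{\frac1{n-1}}\big)^{n-1}.
\end{split}
\end{equation}
Now $k\ge\frac12\min(a,1/y)$, and $\int^\infty\min(\varepsilon a_0,1/y)dy=\infty$ by Cauchy's condensation test. So as $J\to\infty$ with $\varepsilon$ fixed, $h\to\infty$ uniformly outside every neighborhood of $z'=0$. On $\{|z'|\ge\frac12\}$, $h$ changes only by an additive constant once $J\ge2$.

\smallskip
{\em Step 2: the bounded subsolution.} Let $q(x)=(1+e^{x/2})^{-1}$, so that $q'<0$ and $|q''|\le\frac12|q'|$. Put
$$Q(x,s)=-\xi(x-N)^2\,q(s-x).$$
Then $Q_s\ge0$, $|Q_{ss}|\le\frac12Q_s$, $Q_{xs}^2\le CQ_s$, and $|Q_x|+|Q_{xx}|\le C$. By the Cauchy-Schwarz inequality, \eqref{Phi} and \eqref{h},
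$$\ddbar Q(\Phi,h)\ge Q_s\ddbar h-\tfrac34Q_s\gr{h}-C\hat\omega\ge\tfrac14Q_s\ddbar h-C\hat\omega .$$
Let $0\le\xi_1(z')\le1$ be a cutoff function, compactly supported in $\B$ and equal to $1$ for $|z'|\le\frac12$. Set $\hat\rho=\xi_1Q(\Phi,h)$. Then $-1\le\hat\rho\le0$, and $\hat\rho$ has compact support in $T$. On $\{|z'|\ge\frac12\}$, both $\ddbar\hat\rho$ and $Q_s\ddbar h$ tend uniformly to zero as $J\to\infty$. Hence for large $J$, and a constant $C_3$ independent of $N$,
\begin{equation}\label{sub}
\beta:=C_3\hat\omega+\ddbar\hat\rho\ \ge\ \hat\omega+\tfrac14Q_s\ddbar h\qquad\text{on }T .
\end{equation}

\smallskip
{\em Step 3: the measure.} Fix a smooth convex $\ell$ with $\ell(x)=\max(x,0)$ for $|x|\ge1$, and let $v=\Phi+\ell(h-\Phi)$. Then $\max(\Phi,h)\le v\le\max(\Phi,h)+1$ and
$$\ddbar v=(1-\ell')\ddbar\Phi+\ell'\ddbar h+\ell''\gr{(h-\Phi)}\ge0 .$$
Define
$$\nu=\xi(\Phi-N+1)\,(2\ddbar v)^n .$$
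Where $h\ge\Phi+1$, the function $v=h$ depends only on $z'$, so $\nu=0$. Thus $\nu$ is supported in $\{\Phi\le N+1,\ h\le\Phi+1\}$. For large $J$ this set is compact in $T$ and lies in $\{y\ge y_J\}$, where $y_J\to\infty$. On this set, \eqref{Phi}, \eqref{h} and \eqref{sub} give
\begin{equation}\label{dom}
\ddbar v\le C\hat\omega+C{\mathbf 1}_{\{|h-\Phi|\le1\}}\ddbar h\le C\beta,
\end{equation}
because $Q_s(\Phi,h)\ge1/C$ when $\Phi\le N+1$ and $|h-\Phi|\le1$. Hence $\nu\le C\beta^n$.

Let $\rho_N(x)=\sum_{\Psi(p)=x}\hat\rho(p)$ and $g_N\omega_X^n=\Psi_*\nu$. These are smooth and compactly supported in $W_N$. Each sum has at most two terms, and $(\beta_1+\beta_2)^n\ge\beta_1^n+\beta_2^n$ for semipositive forms. This proves (i).

\smallskip
{\em Step 4: proof of} (ii). By \eqref{dom} and \eqref{h},
$$\nu\le C_N\sqrt{-1}\,d\zeta\wedge d\bar\zeta\wedge\big(\ddbar(|z'|^2+h)\big)^{n-1}\le C_Ne^{(n-1)y}\hat\omega^n .$$
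Take $J$ so large that, for $y\ge y_J$, we have $C_Ne^{(n-1)y}\le\frac12e^{ny-1}$ and $e^{-y}\le\varepsilon w(ny)^{1/(n-1)}$. Then \eqref{mass} gives
$$\nu(y\ge y_0)\le C_N\varepsilon^{n-1}w(ny_0)\qquad\text{for }y_0\ge y_J .$$
If $g_N(x)>e^{t-1}$, then at some preimage of $x$ we have $\nu/\hat\omega^n\ge\frac12g_N(x)$, and so $ny>t$ there. Therefore
$$\int_{\{g_N>e^{t-1}\}}g_N\omega_X^n\le2\nu\big(y\ge\max(y_J,t/n)\big)\le C_N\varepsilon^{n-1}w(t).$$
Also $\nu(T)\le C_N\varepsilon^{n-1}w(1)$. So (ii) holds if $\varepsilon$ was chosen small enough.

\smallskip
{\em Step 5: proof of} (iii). We may assume $N>2$. The open set $D=\{v<N\}$ is relatively compact in $T$, and it contains the origin since $v(0,0)\le2$. By \eqref{Phi}, the function $u=\phi\circ\Psi+\Phi$ is bounded and plurisubharmonic, and on $D$
$$(\ddbar u)^n\ge\Psi^*(g_N\omega_X^n)\ge\nu=(\ddbar(2v-N))^n .$$
On $\partial D$ we have $u\le\Phi\le v=2v-N$. The comparison principle \cite{BT} gives $u\le2v-N$ in $D$. At the origin this yields $\phi(\Psi(0,0))\le4-N$. \hfill Q.E.D.

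\medskip
\noindent{\em Proof of Theorem \ref{thm3}.} Apply Lemma \ref{block} with $\eta=\min(\frac12,1-\Lambda^{-1})$, and let $b_N=\int g_N\omega_X^n\le\eta$. For $0<s\le1$, solve
$$(\omega_X+\ddbar\phi_{N,s})^n=(1-sb_N+sg_N)\,\omega_X^n,\qquad\sup\phi_{N,s}=0 .$$
Where this density exceeds $e^t$, $t\ge1$, we have $g_N>e^{t-1}$, and the density is at most $2g_N$. So all these metrics satisfy \eqref{tail}, by (ii). By (iii), $\osc\phi_{N,1}\to\infty$.

We claim that $\osc\phi_{N,s_0}$ is bounded for $s_0=C_2^{-1}(4C_2)^{-n}$. Write $\phi=\phi_{N,s_0}$ and $\rho'=\rho_N/(4C_2)$. By (i), the form $\beta'=\frac14\omega_X+\ddbar\rho'$ is semipositive, and $(\beta')^n\ge s_0g_N\omega_X^n$. Choose $L$, independent of $N$, such that $E=\{\phi\le-L\}$ has $|E|\le4^{-n}$. Let $\psi$ be given by Lemma \ref{aux} for $\omega_X$, $E$ and the constant $3^n$. At a minimum point of $\phi-\rho'-\frac12\psi$,
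$$\omega_X+\ddbar\phi\ge\beta'+\tfrac12(\omega_X+\ddbar\psi).$$
If this point were in $E$, the density of the left side would be at least $s_0g_N+(3/2)^n$, which is false. Hence $\phi\ge-L-1-M_{3^n}(\omega_X)$, as claimed.

Choose $s_0<s_1<\dots<s_l=1$ with $s_{j+1}\le\Lambda s_j$. For some $j$, the sequence $\osc\phi_{N,s_j}$ is bounded and $\osc\phi_{N,s_{j+1}}$ is not. The ratio of the two densities lies between $1-b_N\ge\Lambda^{-1}$ and $\Lambda$. Passing to a subsequence, we take $\phi_N=\phi_{N,s_j}$ and $\psi_N=\phi_{N,s_{j+1}}-\phi_{N,s_j}$. \hfill Q.E.D.

\medskip
\noindent{\em Proof of Theorem \ref{thm4}.} Apply Lemma \ref{block} with $w=1$ and $\eta=2^{-N-1}$. Let $G=c+\sum_Ng_N$, where $c\in[\frac12,1]$ is chosen so that the total mass is one. Each point lies in at most two of the $W_N$. So the partial sums $\rho^{(l)}=\sum_{N\le l}\rho_N$ take values in $[-4,0]$, are $2C_2\omega_X$-plurisubharmonic, and satisfy
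$$C_2\,(2C_2\omega_X+\ddbar\rho^{(l)})^n\ge\sum_{N\le l}g_N\omega_X^n .$$
They decrease to a bounded function $\rho^{(\infty)}$, and the inequality passes to the limit by \cite{BT}. With $\rho=\rho^{(\infty)}/(4C_2)$ we get $G\omega_X^n\le C(\omega_X+\ddbar\rho)^n$. A bounded solution $\phi$ with $\sup\phi=0$ would satisfy $\inf\phi\le4-N$ for every $N$, by (iii). This is impossible. \hfill Q.E.D.

\medskip
We can now give the full range of exponents.

\begin{corollary}\label{cor}
Let $X$ be projective of dimension $n\ge2$, and let $p>0$. The set of K\"ahler metrics \eqref{class} with $\osc\rho\le B$ and ${\mathcal N}_p(\omega)\le K$ is uniform for all $A,B,K$ if and only if $p>n-1$ or $(n,p)=(2,1)$.
\end{corollary}
\noindent{\em Proof of Corollary \ref{cor}.} Sufficiency is Theorem \ref{thm2}. In the other cases, apply Theorem \ref{thm3} with $w(t)=(t\log(e+t))^{1-n}$. The bound
$${\mathcal N}_p(\omega_N)\le C+p\int_1^\infty t^{p-1}w(t)\,dt$$
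is finite when $p<n-1$, and also when $p=n-1\ge2$. Since $M_\Lambda(\omega_N)\to\infty$, the set is not uniform, by Theorem \ref{thm1}. \hfill Q.E.D.

\medskip
\noindent{\bf Remark 4.1.} Let $X$ be an abelian variety with $\omega_X$ flat. Replacing $\phi_N(x)$ and $\psi_N(x)$ by $l^{-2}\phi_N(lx)$ and $l^{-2}\psi_N(lx)$, $l\in{\mathbb N}$, does not change the distribution of the densities. Letting $l\to\infty$ slowly with $N$, we see that in this case Theorem \ref{thm3} holds even with $\phi_N\to0$ uniformly.

\end{document}
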